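\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\W}{{\textstyle\bigwedge}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lk}{lk}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
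\newtheorem{notation}[theorem]{Notation}

\title{Characteristic dependence of asymptotic syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Is characteristic dependence the exception or the rule for syzygies of projective varieties? For any smooth variety of dimension at least two and any prime of good reduction, we prove that reduction changes the Betti table of every sufficiently positive embedding. For $\PP^n$ with $n\geq 2$, the $d$-uple embedding has $\ell$-torsion for all primes $\ell$ up to a constant multiple of $d$, and the torsion fills a range of the Betti table that is optimal up to constants. This proves two conjectures of Booms, Erman, and Yang, and extends them down to the plane.
\end{abstract}

\maketitle

\section{Introduction}

The Betti numbers of a projective variety can go up when it is reduced modulo a prime. This happens for some determinantal varieties~\cite{Has} and for quadratic Veronese embeddings of large dimension~\cite{And,Jon}, but these examples rest on special combinatorics. We are interested in what happens for embeddings of large degree.

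\begin{question}\label{q:ver}
For which $n$ and $d$ does the Betti table of the $d$-uple embedding of $\PP^n$ vary with the characteristic, and at which primes?
\end{question}

\begin{question}\label{q:gen}
Under a very positive embedding, can a smooth variety have the same Betti table as its reduction modulo a prime? If not, which entries change?
\end{question}

Booms, Erman, and Yang~\cite{BEY} proved that characteristic dependence is typical for Stanley--Reisner ideals of random flag complexes. This led them to two conjectures about Question~\ref{q:ver} for $n\geq 7$: the Betti table depends on the characteristic for all $d\gg0$, and the number of primes at which it changes is unbounded as $d\to\infty$. They also asked for the least $n$ for which dependence occurs, which was known to lie between $2$ and $6$.

Following~\cite{BEY}, we say that a Betti table \textbf{has $\ell$-torsion} if it is not the same in characteristics $\ell$ and $0$. We write $K_{p,q}$ for the Koszul cohomology group in column $p$ and row $q$; see \S\ref{sec:background}.

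\begin{theorem}\label{thm:ver}
Let $n\geq 2$ and $r_d=\binom{n+d}{n}-1$.
\begin{enumerate}
\item There is a constant $C$ such that the Betti table of the $d$-uple embedding of $\PP^n$ has $\ell$-torsion for every prime $\ell\leq d/C$.
\item For each finite abelian group $G$ there is a constant $C'$ such that $G$ is a direct summand of $K_{p,q}(\PP^n_\ZZ,\cO;\cO(d))$ whenever $d\gg0$, $2\leq q\leq n$, and
\[
C'd^{q-1}\leq p\leq r_d-C'd^{n-q+1}.
\]
\end{enumerate}
\end{theorem}

Part (1) proves both conjectures, and it shows that the number of bad primes grows at least like $d/\log d$. Rational normal curves have no torsion, so the least $n$ is $2$.

Theorem~\ref{thm:ver} is a consequence of our answer to Question~\ref{q:gen}. Let $X$ be smooth and projective over a ring $R$, with geometrically connected fibers of dimension $n\geq 2$. Fix line bundles $A,P,B$ on $X$ with $A$ ample. Put $L_d=dA+P$, and let $r_d+1$ be the rank of $H^0(X,L_d)$.

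\begin{theorem}\label{thm:main}
Let $R$ be a discrete valuation ring of characteristic $0$ and residue characteristic $\ell>0$, and let $N>1$ be a power of $\ell$. Let $2\leq q\leq n$, and assume that $H^{q-1}(X,B)$ is torsion-free. Then there are polynomials $\varphi$ and $\varphi'$, of degrees $q-1$ and $n-q+1$ and with positive leading coefficients, with the following property. For $d\gg0$ and $\varphi(d)\leq p\leq r_d-\varphi'(d)$, the module $K_{p,q}(X,B;L_d)$ has a direct summand which is a free $R/N$-module of rank
\[
\binom{r_d-\varphi(d)-\varphi'(d)}{p-\varphi(d)}.
\]
\end{theorem}

The hypothesis on $B$ holds automatically when $B=\cO_X$ and $q=2$. Over a number field, the degree that is needed grows at most linearly with the prime.

\begin{theorem}\label{thm:linear}
Let $R=\fo$ be a ring of $S$-integers in a number field. Let $2\leq q\leq n$, and assume that $H^{q-1}(X,B)$ is torsion-free. There is a constant $C$ such that, for every maximal ideal $\fp\subset\fo$ of residue characteristic $\ell$, the module $K_{p,q}(X,B;L_d)$ has $\fp$-torsion whenever $d\geq C\ell$ and $Cd^{q-1}\leq p\leq r_d-Cd^{n-q+1}$.
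\end{theorem}

Here is the idea of the proofs. Take complete intersections $Y,Z\subset X$ of codimension and dimension $q-1$, respectively. Syzygies of $Y$ give classes in $K_{p,q}$, syzygies of $Z$ give functionals on $K_{p,q}$, and the two are paired by a sum of residues over $Y\cap Z$. We choose $Y$ and $Z$ reducible and deform them infinitesimally, with parameters $u_i$ and $t_i$. We arrange that one syzygy of $Y$ is obstructed by a function $\gamma$ which looks like $\sum u_it_i$ on $Y\cap Z$. If $u_i^2=t_i^2=0$, then $\gamma$ has divided powers. The identity $\gamma\cdot\gamma^{[N-1]}=N\gamma^{[N]}$ produces a class killed by $N$, and a functional modulo $N$ detects it because $\binom{2N-1}{N}$ is prime to $\ell$.

The source of the torsion is thus the hypersurface $\sum u_it_i=0$, whose local cohomology was shown by Singh~\cite{Singh} to have $\ell$-torsion for every $\ell$; see~\cite{KMRR} for its relation to line bundles on the incidence correspondence. Our contribution is to find this hypersurface in the syzygies of an arbitrary variety. Detecting syzygies on a subvariety and padding them with linear forms are ideas from~\cite{GL,EL,EEL}. Viewing Koszul cycles as sections over configurations of points is as in~\cite{Voi,ELY}.

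As for earlier work on Question~\ref{q:ver}, Andersen~\cite{And} found $5$-torsion for $d=2$ and $n\geq6$, and Jonsson~\cite{Jon} found further primes, up to $13$, for $d=2$. According to~\cite{BEY}, no example with $d>2$ was known. The large computations for $\PP^2$ in~\cite{CCDL,BEGY} were done modulo one large prime and numerically over the reals, respectively.

\subsection{Asymptotic syzygies and sharpness}\label{subsec:sharp}
Ein and Lazarsfeld~\cite{EL} proved that for $d\gg0$ almost every entry in rows $1,\dots,n$ of the Betti table is nonzero. Theorem~\ref{thm:main} gives an arithmetic counterpart.

\begin{corollary}\label{cor:jump}
Let $R$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item For $d\gg0$, the special and generic fibers of $X$, embedded by $L_d$, have different Betti tables.
\item Suppose that every $H^i(X,B)$ is torsion-free, and let $1\leq q\leq n$. The proportion of $p\in[0,r_d]$ for which $\dim K_{p,q}$ is larger on the special fiber tends to $1$ as $d\to\infty$.
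\end{enumerate}
\end{corollary}

The exponents in Theorem~\ref{thm:main} cannot be improved. Torsion in $K_{p,q}$ forces both $K_{p,q}$ and $K_{p+1,q-1}$ to be nonzero on the special fiber. By Park's vanishing theorem~\cite[Theorem~1.1]{Park}, which holds in every characteristic, the first group vanishes for $p\leq\epsilon d^{q-1}$, for some $\epsilon>0$. If $B$ has no intermediate cohomology on the special fiber, as is the case on $\PP^n$, then the same theorem and duality show that the second vanishes for $p\geq r_d-\epsilon d^{n-q+1}$.

\smallskip

We collect background on Koszul cohomology and residues in \S\ref{sec:background}. The families of complete intersections are constructed in \S\ref{sec:construction}; see Theorem~\ref{thm:families}. In \S\ref{sec:linking} we give a residue criterion for torsion. These are combined in \S\ref{sec:torsion} to prove Theorem~\ref{thm:main}, and in \S\ref{sec:linear} to prove Theorem~\ref{thm:linear}. We end with some questions in \S\ref{sec:questions}.

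\section{Background and Notation}\label{sec:background}

\subsection{Torsion in Betti tables}
We write line bundles additively. For a line bundle $L$ with $V=H^0(X,L)$, the $R$-module $K_{p,q}(X,B;L)$ is the middle homology of
\[
\W^{p+1}V\otimes H^0(B+(q-1)L)\to\W^{p}V\otimes H^0(B+qL)\to\W^{p-1}V\otimes H^0(B+(q+1)L).
\]
Over a field, its dimension is the Betti number $\beta_{p,p+q}$ of $\bigoplus_jH^0(B+jL)$. For $B=\cO_X$ and $L=L_d$ with $d\gg0$, this module is the homogeneous coordinate ring.

Suppose that $R$ is a discrete valuation ring with residue field $k$, and that the modules of sections above commute with reduction. Let $\tau_{p,q}$ be the minimal number of generators of the torsion submodule of $K_{p,q}(X,B;L)$. The universal coefficient theorem gives
\begin{equation}\label{eq:uct}
\dim K_{p,q}(X_k,B;L)=\operatorname{rank}K_{p,q}(X,B;L)+\tau_{p,q}+\tau_{p-1,q+1}.
\end{equation}

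Let $L$ be globally generated, and let $M_L$ be the kernel of $V\otimes\cO_X\to L$. Contraction $\partial$ with the evaluation map gives locally split exact sequences
\[
0\to\W^jM_L\to\W^jV\otimes\cO_X\xrightarrow{\ \partial\ }\W^{j-1}M_L\otimes L\to0.
\]
If $H^i(X,B+jL)=0$ for $i,j>0$, then chasing through these sequences, as in~\cite[Proposition~2.1]{Park}, shows that for $q\geq2$
\begin{equation}\label{eq:kernel}
K_{p,q}(X,B;L)\cong H^{q-1}(X,\cQ\otimes B),\qquad\text{where }\cQ=\W^{p+q-1}M_L\otimes L.
\end{equation}

\subsection{Complete intersections and residues}

\begin{notation}\label{not:main}
Through \S\ref{sec:linking}, $R$ is either a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$, or $R=k$ is an algebraically closed field and $\pi=0$. Put $c=q-1$, $e=n-c$, and $\check B=K_X-B$. Thus $c,e\geq1$. Fix a very ample multiple $H$ of $A$ such that $B+H$ and $\check B+H$ are very ample and, for each $\mathcal F\in\{\cO_X,B,\check B\}$,
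\begin{equation}\label{eq:van}
H^j(X_k,\mathcal F+iH)=0\quad\text{if $i>0$ and $j>0$, or if $i<0$ and $j<n$.}
\end{equation}
A \textbf{form of degree $i$} is a section of $iH$.
\end{notation}

Let $T$ be a Noetherian local $R$-algebra with residue field $k$. A \textbf{complete intersection} in $X_T$ is a subscheme cut out by forms that reduce to a regular sequence on $X_k$; it is flat over $T$. For complete intersections $Y=V(g_1,\dots,g_c)$ and $Z=V(f_1,\dots,f_e)$, put $H_Y=(\sum\deg g_i)H$ and $H_Z=(\sum\deg f_j)H$, and set
\[
U(Y)=H^0(X,B+H_Y),\qquad W(Z)=H^0(Z,\check B+H_Z).
\]
Note that the first sections live on $X$ and the second on $Z$. When $Y$ is given only over $k$, we use $X_k$ in the definition of $U(Y)$. For a vector bundle $\mathcal E$, the Koszul complex of $Y$ gives a connecting map
\[
\theta_Y\colon H^0(Y,\mathcal E(H_Y))\to H^c(X_T,\mathcal E),
\]
which kills restrictions of sections on $X_T$.

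Suppose that $T$ is complete and that the closed fibers of $Y$ and $Z$ meet transversally in a finite set $\Gamma$. Then $Y\cap Z$ is a disjoint union of $T$-points $x_T$, one for each $x\in\Gamma$. Dividing by the Jacobian of $(g_1,\dots,g_c,f_1,\dots,f_e)$ gives an isomorphism
\[
\Res_x\colon(K_X+H_Y+H_Z)|_{x_T}\to T.
\]
We use the following from Grothendieck duality~\cite{Har,Con}. There is a trace map from $H^c(Z,K_X+H_Z)$ to $T$, which commutes with base change and induces Serre duality when $T=k$. Its composite with the connecting map of the Koszul complex of $Y\cap Z$ in $Z$ is $\sum_x\Res_x$, up to a global sign. In particular,
\begin{equation}\label{eq:residue}
\sum_{x\in\Gamma}\Res_x(ab)=0\qquad\text{for $a\in U(Y)\otimes T$ and $b\in W(Z)$.}
\end{equation}

Call $(Y,Z)$ \textbf{unbalanced} if no nonempty subsum of the $\deg g_i$ equals a subsum of the $\deg f_j$. Part (1) below is a version of the Cayley--Bacharach theorem; compare~\cite{EGH}.

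\begin{lemma}\label{lem:CB}
Let $Y,Z\subset X_k$ be unbalanced and meet transversally in $\Gamma$.
\begin{enumerate}
\item The restrictions of $U(Y)$ and $W(Z)$ to $\Gamma$ are each other's annihilators under $\sum_x\Res_x$.
\item Every section of $\check B+H_Z$ on the curve $Z\cap V(g_1,\dots,g_{c-1})$ extends to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul complex of $Z$ and \eqref{eq:van} show that $U(Y)$ surjects onto $H^0(Z,B+H_Y)$. They also show that $H^j(Z,B+iH)=H^j(Z,\check B+iH)=0$ if $0<j<c$ and $i$ is not a subsum of the degrees of the equations of $Z$. The Koszul complex of $g_1,\dots,g_c$ on $Z$ therefore gives an exact sequence
\[
U(Y)\to H^0(\Gamma,B+H_Y)\to H^c(Z,B)=W(Z)^*.
\]
This is (1). The Koszul complex of $g_1,\dots,g_{c-1}$ on $Z$ gives (2).
\end{proof}

\begin{lemma}\label{lem:lift}
Assume that $H^c(X,B)$ is torsion-free. If $Z\subset X_T$ is a complete intersection of codimension $e$ and $T'$ is a quotient of $T$, then $W(Z)\to W(Z_{T'})$ is surjective.
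\end{lemma}

\begin{proof}
The Koszul complex and \eqref{eq:van} give an exact sequence, natural in $T$,
\[
H^0(X,\check B+H_Z)\otimes T\to W(Z)\to H^e(X_T,\check B)\to0.
\]
By duality, the torsion of $H^{e+1}(X,\check B)$ is $\operatorname{Ext}^1_R(H^c(X,B),R)=0$. It follows that $H^e(X_T,\check B)=H^e(X,\check B)\otimes T$, and the lemma follows.
\end{proof}

\subsection{Moving points}\label{subsec:moving}
Let $Y$ be a scheme over $T$, let $U$ be a module of sections of a line bundle on $Y$, and let $D$ be a finite set of $k$-points. A \textbf{relation} on $D$ for $U$ is a linear dependence among the evaluations $U\to k$ at the points of $D$. We call $D$ \textbf{independent} for $U$ if it has no nonzero relation.

Let $Y^D$ be the fiber product over $T$ of copies of $Y$ indexed by $D$. Let $(S,\fm)$ be its local ring at the \textbf{tautological point} $(x)_{x\in D}$. The projections give \textbf{universal points} $\tx\in Y(S)$. After trivializing the line bundle near $D$, an element $a\in U\otimes S$ has values $a(\tx)\in S$. Its \textbf{reduction} is its class modulo $\fm$.

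If $D_1\subset D$ is independent, choose $|D_1|$ elements of $U$ whose evaluation matrix on $D_1$ is invertible. Subtracting a unique $S$-linear combination of them from $a$, we can make it vanish at $\tx$ for all $x\in D_1$. We call this \textbf{correcting} $a$ along $D_1$. The coefficients of the combination lie in the ideal generated by the $a(\tx)$ with $x\in D_1$.

\section{Constructing two families of complete intersections}\label{sec:construction}

Write $u=(u_1,\dots,u_m)$ and $t=(t_1,\dots,t_m)$, and put $R_1=R[u]_{(\pi,u)}$ and $R_2=R[t]_{(\pi,t)}$. All of the geometry that we need is contained in the next theorem.

\begin{theorem}\label{thm:families}
Assume that $H^c(X,B)$ is torsion-free. There are a reduced curve $\Phi\subset X_k$, a dense open set $\Phi^\circ\subset\Phi$, and linearly independent sections $a_1,\dots,a_\rho$ of a line bundle on $\Phi$, with $\rho\geq1$, having the following property.

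For any $m\geq1$ and any distinct $y_1,\dots,y_m\in\Phi^\circ$, there are complete intersections $\cY\subset X_{R_1}$ and $\cZ\subset X_{R_2}$, of codimensions $c$ and $e$, whose closed fibers meet transversally in a set $\Gamma=D\sqcup D'$. There is a point $x_*\in D$ such that, if $S_1$ and $S_2$ are the local rings of $\cY^D$ and $\cZ^{D'}$ at their tautological points, then:
\begin{enumerate}
\item There is $a\in U(\cY)\otimes S_1$ such that $a(\tx)=0$ for $x\in D\setminus\{x_*\}$, and such that $\gamma:=a(\tx_*)$ lies in $(u)S_1$.
\item There is $b\in W(\cZ)\otimes S_2$ whose reduction is nonzero at $x_*$, and whose values $b(\tx)$ for $x\in D'$ generate an ideal $(\gamma_1,\dots,\gamma_\rho)\subset(t)S_2$.
\item Map $S_1$ and $S_2$ to $R[[u,t]]$ using the points of $\cY\cap\cZ$. Then $\gamma$ maps into $(t)$, and there are $\kappa_0,\dots,\kappa_m\in k^\times$ such that, modulo $(\pi)+(t)^2+(t)(u)^2$,
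\[
\gamma_j\equiv\sum_{i=1}^m\kappa_i\,a_j(y_i)\,u_it_i\qquad\text{and}\qquad\gamma\equiv\kappa_0\gamma_1.
\]
\end{enumerate}
\end{theorem}

The closed fibers will be reducible, $Y=Y'\cup Y''$ and $Z=Z'\cup Z''$. We choose $Z'$, $Y'$, $Z''$, $Y''$ in this order, each of much larger degree than the one before. The set $D'$ will consist of a few points of $Z'$ and many points of $Z''$. A section that vanishes on $Z''$ is unaffected by moving the latter points, and this will give (2). Part (1) is harder, since the points of $D$ on $Y'$ are in special position; it comes from Lemma~\ref{lem:hankel}.

\begin{notation}
We make all choices over $k$. By \eqref{eq:van} we can lift the chosen forms and sections on $X_k$ to $X$. We do this once and for all, lifting products factor by factor, and we write $Y_R$, $Z_R$, and so on for the resulting schemes.
\end{notation}

\subsection{The components $Z'$ and $Y'$}
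Choose general forms $g_1,\dots,g_{c-1}$ of degree $1$ and $f_1,\dots,f_{e-1},f'$ of degree $n$. Put
\[
\Sigma=V(g_1,\dots,g_{c-1},f_1,\dots,f_{e-1}),\qquad Z'=V(f_1,\dots,f_{e-1},f'),\qquad C'=\Sigma\cap Z'.
\]
Then $\Sigma$ is a smooth connected surface, and $C'$ is a smooth connected curve of degree $\delta=H\cdot C'\geq2$.

Choose general forms $s_0,s_1,s_2$ of degree $1$ and a general $\sigma\in H^0(X_k,B+cH)$. For $\lambda\in k$, let $F_\lambda=\Sigma\cap V(s_1-\lambda s_0)$. All but finitely many $\lambda$ are \textbf{good}, meaning that $F_\lambda$ is a smooth connected curve which meets $C'$ transversally in $\delta$ points, and that at these points $s_0\sigma\neq0$ and $s_2/s_0$ takes distinct values.

Let $D_0'$ be a set of $h^0(C',\check B+H_{Z'})-1$ general points of $C'$. Up to a scalar, a unique nonzero section $b'$ of $\check B+H_{Z'}$ on $C'$ vanishes on $D_0'$. Choose a finite set $\Lambda$ of good values such that $|\Lambda|>en$ and $D'_0\subset\bigcup_{\lambda\in\Lambda}F_\lambda$. Take it large enough to contain disjoint subsets $\Lambda_0$ and $\Lambda_1$ with
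\[
|\Lambda_0|=2\delta,\qquad|\Lambda_1|=(\delta+1)(2\delta-1)+2,
\]
such that $b'$ has no zero on $F_\lambda\cap C'$ for $\lambda\in\Lambda_1$. Put
\[
g'=\prod_{\lambda\in\Lambda}(s_1-\lambda s_0),\qquad Y'=V(g_1,\dots,g_{c-1},g'),\qquad\Phi=Y'\cap\Sigma=\bigcup_{\lambda\in\Lambda}F_\lambda.
\]
Let $\Gamma_0=Y'\cap Z'=\Phi\cap C'$ and $D_0=\Gamma_0\setminus D_0'$. Fix $x_*\in D_0$ with $b'(x_*)\neq0$.

The pair $(Y',Z')$ is unbalanced. By Lemma~\ref{lem:CB}(2), $b'$ extends to an element of $W(Z')$, still called $b'$, and $D'_0$ is independent for $W(Z')$. By Lemma~\ref{lem:CB}(1), the relations on $D_0$ for $U(Y')$ are the multiples of $\sum_x\Res_x(\,\cdot\,b')$. In particular, $D_0\setminus\{x_*\}$ is independent for $U(Y')$.

\subsection{A section that follows the points}
Because $D_0$ is dependent, a section vanishing on it need not deform when the points move. We show that at least one does.

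\begin{lemma}\label{lem:hankel}
Let $(S_0,\fm)$ be the local ring of $(Y'_R)^{D_0}$ at the tautological point. There is $a'\in U(Y'_R)\otimes S_0$ with $a'(\tx)=0$ for all $x\in D_0$, whose reduction vanishes on $\Gamma_0$ but not on all of $\Phi$.
\end{lemma}

\begin{proof}
We dehomogenize by setting $s_0=1$. For a section $a$, let $\xi(a)$ be the value at $\tx_*$ of its correction along $D_0\setminus\{x_*\}$. Then $\xi(a)=\sum_{x\in D_0}\xi_x\,a(\tx)$ for certain $\xi_x\in S_0$ with $\xi_{x_*}=1$. Modulo $\fm$, this is the relation on $D_0$. So $\xi$ takes values in $\fm$, and $\xi_x$ is a unit whenever $b'(x)\neq0$. It is enough to find $a''$ with $\xi(a'')=0$ whose reduction is as stated. Indeed, correcting such an $a''$ does not change its reduction.

For $\lambda\in\Lambda$ put $E_\lambda(z)=\prod_{\lambda'\in\Lambda\setminus\{\lambda\}}(z-\lambda')$, and define moments
\[
\mu_{\lambda,j}=E_\lambda(\lambda)\sum_{x\in D_0\cap F_\lambda}\xi_x\,\sigma(\tx)\,s_2(\tx)^j,\qquad0\leq j\leq2\delta.
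\]
Let $Q(z_0,\dots,z_{2\delta})=\det(z_{i+j})_{0\leq i,j\leq\delta}$ be the Hankel determinant. The sum above has at most $\delta$ terms, so $Q(\mu_\lambda)=0$.

Let $l_\nu(z)$, for $\nu\in\Lambda_0$, be the Lagrange polynomials of $\Lambda_0$; they have degree $2\delta-1$. Put $p_j(z)=\sum_{\nu\in\Lambda_0}\mu_{\nu,j}l_\nu(z)$. For $\lambda\in\Lambda_1$ and $0\leq j\leq 2\delta$, put
\[
a_{\lambda,j}=\sigma s_2^j\Big(E_\lambda(s_1)-\sum_{\nu\in\Lambda_0}l_\nu(\lambda)E_\nu(s_1)\Big).
\]
The polynomial in parentheses has degree at most $|\Lambda|-1-2\delta$. To see this, note that $\frac1{z-\lambda}-\sum_\nu\frac{l_\nu(\lambda)}{z-\nu}$ vanishes to order at least $2\delta+1$ at infinity. Hence $a_{\lambda,j}\in U(Y'_R)$. Since $s_1(\tx)=\lambda'$ for $x\in F_{\lambda'}$, we have
\[
\xi(a_{\lambda,j})=\mu_{\lambda,j}-p_j(\lambda),
\]
and in particular this difference lies in $\fm$. Expanding $Q(\mu_\lambda)=0$ around $p(\lambda)$ gives
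\[
0=Q(p(\lambda))+\sum_jC_{\lambda,j}\,\xi(a_{\lambda,j}),\qquad C_{\lambda,j}\equiv\partial_jQ(p(\lambda))\equiv\partial_jQ(\mu_\lambda)\pmod\fm.
\]

The units $w_\lambda=\prod_{\lambda'\in\Lambda_1\setminus\{\lambda\}}(\lambda-\lambda')^{-1}$ satisfy $\sum_{\lambda\in\Lambda_1}w_\lambda h(\lambda)=0$ for every polynomial $h$ of degree at most $(\delta+1)(2\delta-1)$. This applies to $h(z)=Q(p(z))$. Therefore
\[
a''=\sum_{\lambda\in\Lambda_1}\sum_jw_\lambda C_{\lambda,j}\,a_{\lambda,j}
\]
satisfies $\xi(a'')=0$. It also applies to $h(z)=l_\nu(z)\,\partial_jQ(p(z))$. So the terms involving $E_\nu$ for $\nu\in\Lambda_0$ cancel modulo $\fm$, and
\[
a''\equiv\sigma\sum_{\lambda\in\Lambda_1}w_\lambda E_\lambda(s_1)\sum_j\partial_jQ(\mu_\lambda)\,s_2^j\pmod\fm.
\]

For $\lambda\in\Lambda_1$, the Hankel matrix of $\mu_\lambda$ has rank exactly $\delta$ modulo $\fm$. Its kernel is spanned by the coefficient vector of $h_\lambda(z)=\prod_{x\in F_\lambda\cap C'}(z-s_2(x))$. Its adjugate is thus a nonzero multiple of the tensor square of that vector, and the inner sum is a nonzero multiple of $h_\lambda(s_2)^2$. We conclude that the reduction of $a''$ vanishes on $F_\lambda$ for $\lambda\in\Lambda\setminus\Lambda_1$, and restricts to a nonzero multiple of $\sigma h_\lambda(s_2)^2$ on $F_\lambda$ for $\lambda\in\Lambda_1$. The latter section vanishes on $F_\lambda\cap C'$. It is not identically zero, because $s_2$ is nonconstant on $F_\lambda$.
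\end{proof}

Consider the restrictions to $\Phi$ of the sections in $U(Y')$ that vanish on $\Gamma_0$. Let $a_1,\dots,a_\rho$ be a basis of this space, with $a_1$ given by the reduction of $a'$. Let $\Phi^\circ$ be the smooth locus of $\Phi\setminus C'$, and fix distinct points $y_1,\dots,y_m\in\Phi^\circ$.

\subsection{The components $Z''$ and $Y''$}
Let $f''$ be general among the forms of a sufficiently large degree that vanish at the $y_i$. By Bertini's theorem, $C''=\Sigma\cap V(f'')$ is a smooth connected curve which meets $C'$ and $\Phi$ transversally, and which avoids $\Gamma_0$ and the zeros of $b'$ on $C'$. Put
\[
Z=V(f_1,\dots,f_{e-1},f'f''),\qquad\Gamma_1=\Phi\cap C'',\qquad b_0=f''b'\in W(Z).
\]
The pair $(Y',Z)$ is unbalanced, and $Y'\cap Z=\Gamma_0\sqcup\Gamma_1$. By Lemma~\ref{lem:CB}(1), the relations on $\Gamma_1$ for $W(Z)$ are spanned by
\begin{equation}\label{eq:relations}
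\xi^j=\sum_{x\in\Gamma_1}\Res_x(a_j\,\cdot\,),\qquad1\leq j\leq\rho,
\end{equation}
where the residues are those of the pair $(Y',Z)$.

Given forms $f^{(i)}$ of the same degree as $f'f''$, deform $Z$ over $k[t]/(t)^2$ by replacing its last equation with
\begin{equation}\label{eq:deform}
f'f''+\textstyle\sum_it_if^{(i)}.
\end{equation}
By Lemma~\ref{lem:lift}, $b_0$ lifts to this deformation. Away from $V(f')$ we have $b_0=0$, so there a lift has the form $\sum t_i\beta_i$. Changing the lift changes the $\beta_i$ by arbitrary elements of $W(Z)$.

\begin{lemma}\label{lem:beta}
There are a finite set $E\subset C''\setminus(C'\cup\Gamma_1)$, forms $f^{(1)},\dots,f^{(m)}$, and a lift $b^\natural$ of $b_0$ such that:
\begin{enumerate}
\item $E$ is independent for the sections in $W(Z)$ that vanish on $\Gamma_1$, and every section in $W(Z)$ that vanishes on $\Gamma_1\cup E$ vanishes on $C''$.
\item The sections $\beta_i$ attached to $b^\natural$ vanish on $\Gamma_1\cup E$. On $C''$, the section $\beta_i$ has a simple zero at $y_i$ and vanishes to order at least two at $y_{i'}$ for $i'\neq i$.
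\end{enumerate}
\end{lemma}

\begin{proof}
First let the $f^{(i)}$ run through a basis of all forms of their degree, and choose any lift. Let $\Omega^{\reg}$ be the restriction of $W(Z)$ to $C''$. Let $\Omega$ be the space of rational sections on $C''$ spanned by $\Omega^{\reg}$ and the $\beta_i$. By making a linear substitution in $t$ and changing the lift, we see that any $m$ elements of $\Omega$ arise as $\beta_1,\dots,\beta_m$ for suitable forms and a suitable lift.

Near a point of $C'\cap C''$, extend $b'$ locally and write the lift as $f''b'+\sum t_ib_i$. Then \eqref{eq:deform} gives
\[
\beta_i=b_i-b'f^{(i)}/f'.
\]
As $b'$ is nonzero on $C'\cap C''$, the polar part of $\beta_i$ records the values of $f^{(i)}$ there. Since $\deg f''$ is large, this set contains $m+\rho$ points which the forms separate. Hence $\dim\Omega\geq\dim\Omega^{\reg}+m+\rho$.

Let $\Omega_0\subset\Omega$ and $\Omega_0^{\reg}\subset\Omega^{\reg}$ be the subspaces of sections vanishing on $\Gamma_1$. The first has codimension at most $|\Gamma_1|$. By \eqref{eq:relations}, the second has codimension at least $|\Gamma_1|-\rho$. Thus
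\[
\dim\Omega_0\geq\dim\Omega_0^{\reg}+m.
\]
The derivatives at $y_1,\dots,y_m$ along $C''$ are independent functionals on $\Omega_0$. In fact, they are already independent on the sections $g'w$ with $w\in H^0(X_k,\check B+H_Z-|\Lambda|H)$, again because $\deg f''$ is large. Their common kernel $\Omega_1\subset\Omega_0$ therefore satisfies $\dim\Omega_1\geq\dim\Omega_0^{\reg}$.

Let $E$ consist of $\dim\Omega_0^{\reg}$ general points of the irreducible curve $C''$. It is independent for both $\Omega_0^{\reg}$ and $\Omega_1$. The first fact gives (1). The second shows that the values on $E$ and the derivatives at the $y_i$ are jointly independent on $\Omega_0$, which gives (2).
\end{proof}

Finally, let $g''$ be general among the forms of a sufficiently large degree that vanish on $E$. It meets $C'\cup C''$ transversally and avoids $\Gamma_0\cup\Gamma_1$. Put
\[
Y=V(g_1,\dots,g_{c-1},g'g''),\qquad\Gamma=Y\cap Z,\qquad D'=D_0'\cup\Gamma_1\cup E,\qquad D=\Gamma\setminus D'.
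\]
The pair $(Y,Z)$ is unbalanced and meets transversally. We have $D_0\subset D$, and the other points of $D$ lie on $V(g'')\setminus V(g')$.

\begin{lemma}\label{lem:ranks}
The set $D\setminus\{x_*\}$ is independent for $U(Y)$. Every relation on $D'$ for $W(Z)$ is supported on $\Gamma_1$, and so is a combination of $\xi^1,\dots,\xi^\rho$.
\end{lemma}

\begin{proof}
Suppose that $w\in W(Z)$ vanishes on $D'$. By Lemma~\ref{lem:beta}(1) it vanishes on $C''$. On $C'\cup C''$ it is then $f''$ times a section on $C'$ that vanishes on $D_0'$, and hence it is a multiple of $b_0$. By Lemma~\ref{lem:CB}(1), $b_0$ gives the only relation on $D$ for $U(Y)$, up to a scalar. The first claim follows since $b_0(x_*)\neq0$.

For the second claim, take a relation on $D'$. Applying it to $f''W(Z')$ shows that its coefficients on $D_0'$ are zero. Applying it to the sections that vanish on $\Gamma_1$ then shows that its coefficients on $E$ are zero.
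\end{proof}

\subsection{The families and the proof of Theorem~\ref{thm:families}}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Choose forms $g^{(i)}$ of the same degree as $g'g''$, with $g^{(i)}$ nonzero at $y_i$ and zero at the other points of $D'$. Define
\[
\cY=V\big(g_1,\dots,g_{c-1},\,g'g''+\textstyle\sum u_ig^{(i)}\big),\qquad
\cZ=V\big(f_1,\dots,f_{e-1},\,f'f''+\textstyle\sum t_if^{(i)}\big).
\]

(1) Modulo $(u)$, the universal points indexed by $D_0$ lie on $Y'_R$, and those indexed by $D\setminus D_0$ lie on $V(g'')$. So $g''a'$ vanishes at all of them, where $a'$ is as in Lemma~\ref{lem:hankel}. Lift $g''a'$ to $U(\cY)\otimes S_1$ and correct it along $D\setminus\{x_*\}$, using Lemma~\ref{lem:ranks}. The result $a$ is unchanged modulo $(u)$, so $\gamma\in(u)$. The reduction of $a$ restricts to $g''a_1$ on $\Phi$.

(2) Lift $b'$ to $W(Z'_R)$ by Lemma~\ref{lem:lift}, and correct it along $D_0'$ over the local ring of $(Z'_R)^{D_0'}$. Multiplying by $f''$ gives an element of $W(Z_R)\otimes S_2/(t)$ which depends only on the universal points indexed by $D'_0$. It vanishes at all the universal points, since the remaining ones lie on $V(f'')$.

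Let $D''\subset D'$ be a maximal independent subset for $W(Z)$. By Lemma~\ref{lem:ranks}, it is the union of $D_0'$, $E$, and a maximal independent subset of $\Gamma_1$. Lift our element to $W(\cZ)\otimes S_2$ and correct it along $D''$. The result $b$ is unchanged modulo $(t)$. Thus $b$ has reduction $b_0$, and $b(\tx)\in(t)$ for all $x\in D'$. Lift the coefficients $\xi^j_x$ of \eqref{eq:relations} to $R$, and put
\[
\gamma_j=\sum_{x\in\Gamma_1}\xi^j_x\,b(\tx).
\]
The matrix $(\xi^j_x)$, with columns indexed by $x\in D'\setminus D''$, has full column rank modulo $\pi$, because the $\xi^j$ span the relations. So the $\gamma_j$ generate the same ideal as the $b(\tx)$.

(3) Write $x_T$ for the point of $\cY\cap\cZ$ over $T=R[[u,t]]$ that lifts $x\in\Gamma$. We compute modulo $(\pi)+(t)^2+(u)^2$. Let $x(u)$ denote $x_T$ modulo $(t)$. By the choice of the $g^{(i)}$, we have $x(u)=x$ for $x\in D'\setminus\{y_1,\dots,y_m\}$. The point $y_i(u)$ moves along $C''$, by a nonzero multiple of $u_i$.

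In particular the points of $D'_0$ do not move, so $b\equiv b_0$ modulo $(t)$. Hence
\[
b=b^\natural+\sum_it_i\Big(w_i+\sum_{i'}u_{i'}w_{ii'}\Big)
\]
for some $w_i,w_{ii'}\in W(Z)$. Both $b$ and the $\beta_i$ vanish on $D''\cap C''$, so the $w_i$ do as well. They then vanish on $\Gamma_1\cup E$, and so on $C''$. By Lemma~\ref{lem:beta}(2), $\beta_i(x(u))$ is a nonzero multiple $\kappa_i'u_i$ of $u_i$ if $x=y_i$, and it is zero for all other $x\in\Gamma_1$. For $x\in\Gamma_1$ we obtain
\begin{equation}\label{eq:bvalue}
b(x_T)=\sum_{i,i'}t_iu_{i'}\,w_{ii'}(x)+\begin{cases}\kappa_i'u_it_i&\text{if }x=y_i,\\0&\text{otherwise.}\end{cases}
\end{equation}
The relation $\xi^j$ kills each $w_{ii'}$. Moreover, $\xi^j_{y_i}$ is $a_j(y_i)$ times a nonzero constant which does not depend on $j$. Since $\gamma_j\in(t)$, this proves the formula for $\gamma_j$.

Now apply \eqref{eq:residue} to $a$ and $b$ over $T$. The section $a$ vanishes at $x_T$ for $x\in D\setminus\{x_*\}$, and $b$ vanishes at $x_T$ for $x\in D_0'\cup E$. As $b$ is a unit at $x_*$, we find
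\[
(\text{unit})\cdot\gamma=\sum_{x\in\Gamma_1}\Res_x(ab).
\]
Thus $\gamma\in(t)$. By \eqref{eq:bvalue}, modulo $(\pi)+(t)^2+(t)(u)^2$ we may replace $a$ by its reduction and the Jacobians by their values on the closed fiber. On $\Gamma_1$, the Jacobian of $(Y,Z)$ is $g''$ times that of $(Y',Z)$. The factors $g''$ cancel, and the right-hand side becomes $\gamma_1$.
\end{proof}

\section{Appearance of torsion in Koszul cohomology}\label{sec:linking}

We now give a criterion for torsion in terms of residues. In this section $R$ is a complete discrete valuation ring of characteristic $0$, and $N>1$ is a power of its residue characteristic. Fix $\nu\geq2$ and put
\[
T_1=R[u]/(u_1^\nu,\dots,u_m^\nu),\qquad T_2=R[t]/(t_1^\nu,\dots,t_m^\nu),\qquad T=T_1\otimes_RT_2.
\]
Let $\cY\subset X_{T_1}$ and $\cZ\subset X_{T_2}$ be complete intersections of codimensions $c$ and $e$. Suppose that their closed fibers $Y$ and $Z$ meet transversally in $\Gamma=D\sqcup D'$. Put $U=U(\cY)$, and let $W$ be a finite free $T_2$-module with a map to $W(\cZ)$.

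Let $L$ be a globally generated line bundle, and let $V=H^0(X,L)$ have rank $r+1$. We assume the following, all of which hold for $L=L_d$ with $d\gg0$:
\begin{itemize}
\item $L$ has no higher cohomology on $X_k$, $Y$, or $Z$, and $B+jL$ has none on $X_k$ for $j>0$;
\item $V\otimes k$ surjects onto the sections of $L$ on each of $Y$, $Z$, and $\Gamma$, and the three kernels satisfy $I_\Gamma=I_Y+I_Z$.
\end{itemize}
By cohomology and base change, the corresponding kernels $I_\cY\subset V\otimes T_1$, $I_\cZ\subset V\otimes T_2$, and $I\subset V\otimes T$ are direct summands which lift $I_Y$, $I_Z$, and $I_\Gamma$.

\begin{defn}
An \textbf{$N$-cycle} on $(\cY,D)$ is an element $\alpha\in U\otimes H^0(\cY^D,L^{\boxtimes D})$ such that:
\begin{enumerate}
\item for each $x\in D$, the value of $\alpha$ at the $x$-th universal point is divisible by $N$, as a section of $L^{\boxtimes D}\otimes\mathrm{pr}_x^*(B+H_Y)$ on $\cY^D$;
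\item $\alpha$ vanishes modulo $N^2$ at every $D$-tuple of points of $\cY_T\cap\cZ_T$ other than the tautological tuple $(x_T)_{x\in D}$.
\end{enumerate}
An $N$-cycle $\psi\in W\otimes H^0(\cZ^{D'},L^{\boxtimes D'})$ on $(\cZ,D')$ is defined in the same way. Trivialize $L$ at each $x_T$, and let $\alpha_D\in U\otimes T$ and $\psi_{D'}\in W\otimes T$ be the values at the tautological tuples. The \textbf{linking number} is
\[
\lk(\alpha,\psi)=\sum_{x\in D}\Res_x\Big(\frac{\alpha_D(x_T)}{N}\,\psi_{D'}(x_T)\Big)\in T.
\]
\end{defn}

\begin{proposition}\label{prop:linking}
Suppose that there are $N$-cycles with $\lk(\alpha,\psi)\notin\pi T$. Put
\[
p_0=h^0(Z,L)-|D'|-q,\qquad\mu=r+1-h^0(Y,L)-h^0(Z,L)+|\Gamma|.
\]
Then for $0\leq j\leq\mu$, the module $K_{p_0+j,q}(X,B;L)$ has a direct summand which is free of rank $\binom\mu j$ over $R/N$.
\end{proposition}

\begin{proof}
Multiplying $\alpha$ by a monomial in $u$ and $\psi$ by a monomial in $t$, we may assume that, modulo $\pi$, the linking number is a nonzero multiple of the socle monomial $\prod(u_it_i)^{\nu-1}$. Put $p=p_0+j$ and $K=K_{p,q}(X,B;L)$, and identify $K$ with $H^c(X,\cQ\otimes B)$ by \eqref{eq:kernel}.

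\emph{Koszul chains.} By the K\"unneth formula, $\alpha$ lies in $U\otimes H^0(\cY,L)^{\otimes D}$. Apply a fixed splitting $H^0(\cY,L)\to V\otimes T_1$ in each factor, and project to the exterior power. This gives
\[
\hat\alpha\in\W^{|D|}V\otimes U\otimes T_1.
\]
The restriction of $\partial\hat\alpha$ to $\cY$ is the signed sum of the images of the values of $\alpha$ at the universal points. So $\partial\hat\alpha|_\cY=N\eta$ for a section $\eta$, which is unique because $\cY$ is flat over $R$. In the same way we get $\hat\psi\in\W^{|D'|}V\otimes W$ such that $\partial\hat\psi$ is divisible by $N$ on $\cZ$.

\emph{Torsion classes.} Let $\varepsilon\in\W^{p+q-|D|}I_\cY$. Since $\partial\varepsilon=0$ on $\cY$, we have
\[
\partial(\varepsilon\wedge\hat\alpha)|_\cY=\pm N\,\varepsilon\wedge\eta.
\]
By flatness $\varepsilon\wedge\eta$ is killed by $\partial$, so it is a section of $\cQ\otimes(B+H_Y)$ on $\cY$. Its multiple by $N$ extends to a section of this bundle on $X_{T_1}$, since $U$ consists of sections on $X$. Thus $\theta_\cY(\varepsilon\wedge\eta)\in K\otimes T_1$ is killed by $N$. Let $[\varepsilon]\in K$ be its coefficient of $\prod u_i^{\nu-1}$.

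\emph{Functionals.} The wedge product into $\W^rM_L\otimes L\cong\det V\otimes\cO_X\cong\cO_X$ identifies $\cQ^*$ with $\W^{r+1-p-q}M_L$. Let $\varepsilon'\in\W^{r+1-p-q-|D'|}I_\cZ$. On the reduction $\cZ_N$ of $\cZ$ modulo $N$, the element $\varepsilon'\wedge\hat\psi$ is killed by $\partial$. It is therefore a section of $\cQ^*\otimes(\check B+H_Z)$ there. Restriction, multiplication by this section, and the trace give
\[
K\to H^c(\cZ_N,\cQ\otimes B)\to H^c(\cZ_N,K_X+H_Z)\to T_2/N.
\]
Taking the coefficient of $\prod t_i^{\nu-1}$, we obtain an $R$-linear map $\phi_{\varepsilon'}\colon K\to R/N$.

\emph{The pairing.} The Koszul complex of $\cY$ restricts on $\cZ_T$ to the Koszul complex of $\cY_T\cap\cZ_T$. Hence, up to sign, $\phi_{\varepsilon'}([\varepsilon])$ is the coefficient of the socle monomial in
\begin{equation}\label{eq:pairing}
\sum_{x\in\Gamma}\Res_x\big(\varepsilon\wedge\eta\wedge\varepsilon'\wedge\hat\psi\big)\in T/N.
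\end{equation}
The product $\varepsilon\wedge\varepsilon'$ has degree $r+1-|\Gamma|$, so it lies in $\det I$. In \eqref{eq:pairing} we may therefore compute $\eta$ and $\hat\psi$ in the exterior algebra of $(V\otimes T)/I$.

This quotient has a basis $\mathbf e_x$ dual to the points $x_T$. Write $\mathbf e_D$ for the wedge product of the $\mathbf e_x$ with $x\in D$, and similarly for $D'$. The second condition on $N$-cycles gives
\[
\hat\alpha\equiv\mathbf e_D\otimes\alpha_D,\qquad\hat\psi\equiv\mathbf e_{D'}\otimes\psi_{D'}\pmod{N^2}.
\]
Let $\partial_x$ be contraction at $x_T$. Modulo $N$, the value $\eta(x_T)$ is zero for $x\in D'$, and it equals $\partial_x\mathbf e_D\cdot\alpha_D(x_T)/N$ for $x\in D$. For $x\in D$ we have
\[
\varepsilon\wedge\partial_x\mathbf e_D\wedge\varepsilon'\wedge\mathbf e_{D'}=\pm\,\partial_x(\varepsilon\wedge\varepsilon'\wedge\mathbf e_D\wedge\mathbf e_{D'}),
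\]
with a sign that does not depend on $x$. So \eqref{eq:pairing} equals $\pm\lk(\alpha,\psi)$ times the element $\varepsilon\wedge\varepsilon'\wedge\mathbf e_D\wedge\mathbf e_{D'}$ of $\det V\otimes T\cong T$. It follows that $\phi_{\varepsilon'}([\varepsilon])$ is a unit if and only if $\varepsilon\wedge\varepsilon'$ has nonzero image in $\det I_\Gamma$.

\emph{Counting.} The space $I_Y\cap I_Z$ has dimension $\mu$; choose a basis $v_1,\dots,v_\mu$. Extend it to bases of $I_Y$ and of $I_Z$, and let $\varepsilon_0$ and $\varepsilon_0'$ be the wedge products of the added vectors. The degree of $\varepsilon_0$ is $h^0(Z,L)-|\Gamma|$. For $J\subset\{1,\dots,\mu\}$ with $|J|=j$, lift $\varepsilon_0\wedge v_J$ to $\varepsilon_J\in\W I_\cY$, and lift $\varepsilon'_0\wedge v_{J^c}$ to $\varepsilon'_J\in\W I_\cZ$. These have the required degrees.

The matrix $\big(\phi_{\varepsilon'_{J'}}([\varepsilon_J])\big)$ is diagonal and invertible modulo $\pi$. So the composite
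\[
(R/N)^{\binom\mu j}\to K\to(R/N)^{\binom\mu j}
\]
defined by the $[\varepsilon_J]$ and the $\phi_{\varepsilon'_J}$ is an isomorphism.
\end{proof}

\section{Torsion in the Betti tables of $X$}\label{sec:torsion}

To apply Proposition~\ref{prop:linking} to the families of Theorem~\ref{thm:families}, we use divided powers. Suppose that $h=h_1+\dots+h_s$ in a flat $R$-algebra, with each $h_i^2=0$. Then $h^{[j]}=h^j/j!$ belongs to the algebra, as it is the $j$-th elementary symmetric function of the $h_i$. When $\nu=2$, this applies to all elements of the ideals $(u)$ and $(t)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Koszul cohomology commutes with flat base change, and an unramified extension of discrete valuation rings preserves elementary divisors. We may therefore assume that $R$ is complete and $k$ is algebraically closed.

Let $\Phi$ and $a_1,\dots,a_\rho$ be as in Theorem~\ref{thm:families}, and put $m=N+\rho(N-1)$. Consider the tensor
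\[
\Theta=\sum_\iota a_{\iota(1)}\otimes\dots\otimes a_{\iota(m)},
\]
where $\iota\colon\{1,\dots,m\}\to\{1,\dots,\rho\}$ runs over the maps that take the value $1$ exactly $2N-1$ times and each other value exactly $N-1$ times. Since the $a_j$ are independent, $\Theta$ is a nonzero section on the reduced scheme $\Phi^m$. Choose distinct points $y_i\in\Phi^\circ$ with $\Theta(y_1,\dots,y_m)\neq0$.

Apply Theorem~\ref{thm:families} to these points, and restrict the families to $T_1$ and $T_2$ with $\nu=2$. For $W$, take the restriction of a free module that surjects onto the sections $W(\cZ)$ of the original family, and lift $b$ to it. Put
\[
\hat a=\gamma^{[N-1]}a,\qquad\hat b=\gamma_1^{[N-1]}\cdots\gamma_\rho^{[N-1]}\,b.
\]
Because $h\cdot h^{[N-1]}=Nh^{[N]}$, the values of $\hat a$ and $\hat b$ at the universal points are all divisible by $N$.

Let $\mathcal K\subset U\otimes\cO_{\cY^D}$ be the coherent subsheaf of sections whose values at the universal points are divisible by $N$. Then $\hat a$ is a germ of $\mathcal K$. By Serre vanishing, for $d\gg0$ there is a global section $\alpha$ of $\mathcal K\otimes L_d^{\boxtimes D}$ which agrees with $\hat a$ at the tautological point and with $0$ at the other points of $\Gamma^D$, modulo any fixed power of the maximal ideals. As $T/N^2$ is Artinian, a large enough power makes $\alpha$ an $N$-cycle with $\alpha_D\equiv(\text{unit})\cdot\hat a$ modulo $N^2$. We obtain an $N$-cycle $\psi$ from $\hat b$ in the same way.

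Only $x_*$ contributes to the linking number modulo $N$, and $b$ is a unit there. Thus
\[
\lk(\alpha,\psi)\equiv(\text{unit})\cdot\gamma^{[N]}\gamma_1^{[N-1]}\cdots\gamma_\rho^{[N-1]}\pmod N.
\]
This product lies in $(t)^m$, and $(t)^{m+1}=0$. So it depends only on the parts of $\gamma$ and the $\gamma_j$ that are linear in $t$. It is a sum over the ways of distributing $t_1,\dots,t_m$ among the factors, with $N$ of them going to $\gamma$ and $N-1$ going to each $\gamma_j$. By Theorem~\ref{thm:families}(3) and the vanishing of $(u)^{m+1}$, modulo $\pi$ it equals
\[
\kappa_0^N\kappa_1\cdots\kappa_m\binom{2N-1}{N}\,\Theta(y_1,\dots,y_m)\prod_{i=1}^mu_it_i.
\]
Since $N$ is a power of $\ell$, Lucas's theorem gives $\binom{2N-1}{N}\equiv1\pmod\ell$. Hence $\lk(\alpha,\psi)\notin\pi T$.

Proposition~\ref{prop:linking} now gives the theorem, with
\[
\varphi(d)=\chi(Z,L_d)-|D'|-q,\qquad\varphi'(d)=\chi(Y,L_d)-|D|+q-1.
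\]
These polynomials have degrees $\dim Z=q-1$ and $\dim Y=n-q+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jump}]
The map $H^0(X,\cO_X)\to H^0(X_k,\cO_{X_k})=k$ is surjective, so $H^1(X,\cO_X)$ is torsion-free. Part (1) follows from Theorem~\ref{thm:main} with $q=2$, together with \eqref{eq:uct}.

In part (2), all the relevant modules of sections commute with reduction for $d\gg0$. By \eqref{eq:uct}, torsion in $K_{p,q}$ raises the Betti numbers at both $(p,q)$ and $(p+1,q-1)$. So Theorem~\ref{thm:main} accounts for all but $O(d^{n-1})$ entries in each of the rows $1,\dots,n$, while $r_d$ grows like $d^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ver} (2)]
Write $G$ as a sum of cyclic groups of prime power order. For each order $N=\ell^i$ that occurs, apply Theorem~\ref{thm:main} over $\ZZ_{(\ell)}$. If $C'$ is large, then throughout the stated range the multiplicity of $\ZZ/N$ is at least $r_d-\varphi(d)-\varphi'(d)$, which tends to infinity. The structure theorem for finitely generated abelian groups completes the proof.
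\end{proof}

\section{A linear bound on the degree}\label{sec:linear}

In \S\ref{sec:torsion} the families depended on $N$. To control $d$, we now use one pair of families for all large primes, with $\nu=N=\ell$. Divided powers are replaced by the following calculation.

\begin{lemma}\label{lem:frobenius}
Let $R$ be as in \S\ref{sec:linking}, with residue characteristic $\ell$. Let $\vartheta_1,\dots,\vartheta_\rho$ be linear forms in variables $v_1,\dots,v_m$ over $R$ which are independent modulo $\pi$. Suppose that at least $2\rho+1$ coefficients of $\vartheta_1$ are units. Then
\[
\frac{\vartheta_1^\ell}{\ell}\,(\vartheta_1\cdots\vartheta_\rho)^{\ell-1}\in R[v]/(v_1^\ell,\dots,v_m^\ell)
\]
is nonzero modulo $\pi$.
\end{lemma}

\begin{proof}
Write $\vartheta_1=\sum h_iv_i$. The first factor is the class of the polynomial $\Delta=\big(\vartheta_1^\ell-\sum h_i^\ell v_i^\ell\big)/\ell$. Now work over $k$. The ideal $(v_1^\ell,\dots,v_m^\ell)$ is invariant under linear changes of coordinates, so we may use coordinates that include the $\vartheta_j$. The product is then nonzero unless the restriction of $\Delta$ to $V(\vartheta_1,\dots,\vartheta_\rho)$ is a linear combination of $\ell$-th powers. In that case $d\Delta$ vanishes on this subspace.

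Let $\Pi$ be the space of vectors in $V(\vartheta_1,\dots,\vartheta_\rho)$ supported on $2\rho+1$ fixed coordinates with $h_i\neq0$. Then $\dim\Pi\geq\rho+1$. If $d\Delta$ vanishes on $\Pi$, then $\sum h_i^\ell v_i^{\ell-1}v_i'=0$ for all $v,v'\in\Pi$. Differentiating in $v$ gives
\[
\sum h_i^\ell v_i^{\ell-2}v_i'v_i''=0\qquad\text{for all }v,v',v''\in\Pi.
\]
Take $v\in\Pi$ with maximal support. Then $\Pi$ is isotropic for a nondegenerate bilinear form on a space of dimension at most $2\rho+1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Theorem~\ref{thm:main}, any finite set of primes can be handled by enlarging $C$. Apply Theorem~\ref{thm:families} over $R=k=\overline\QQ$, with $m=3\rho+1$. Choose the points so that the matrix $(a_j(y_i))_{i,j\leq\rho}$ is invertible and $a_1(y_i)\neq0$ for $i>\rho$.

We first clear denominators. Write $\gamma=\sum u_i\gamma^{(i)}$. Choose a section $\chi$ of $(d_0A)^{\boxtimes D}$ on $\cY^D$, for some $d_0$, which is nonzero at the tautological point and zero at the other points of $\Gamma^D$. Choose it so that $a$ and the $\gamma^{(i)}$ are defined, and Theorem~\ref{thm:families}(1) holds, wherever $\chi\neq0$. After replacing $\chi$ by a power, $\chi a$ and the $\chi\gamma^{(i)}$ extend to global sections. This gives global sections $a^\flat$ and $\gamma^\flat$ extending $\chi a$ and $\chi\gamma$, with $\gamma^\flat$ a combination of the $u_i$. For some $\nu_0$, the values of $\chi^{\nu_0}a^\flat$ at the universal points are everywhere multiples of $\gamma^\flat$.

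Do the same on $\cZ^{D'}$. We obtain $\chi'$, $b^\flat$, and sections $\gamma_j^\flat$ which are combinations of the $t_i$, such that the values of $(\chi')^{\nu_0}b^\flat$ lie in the subsheaf generated by the $\gamma_j^\flat$.

These finitely many data are defined over a ring $\fo'\supset\fo$ of $S$-integers in a larger number field, after inverting polynomials in $u$ and in $t$ with nonzero constant terms. Invert finitely many more primes. We may then assume that the intersection at $u=t=0$ is transverse and split over $\fo'$, and that the finitely many nonzero constants above are units. These include the $\kappa_i$, the determinant of $(a_j(y_i))_{i,j\leq\rho}$, the $a_1(y_i)$ for $i>\rho$, and the values of $\chi$, $\chi'$, and $b$ that were required to be nonzero. By Serre vanishing over $\fo'$, the assumptions of \S\ref{sec:linking} on $L_d$ hold at all primes of $\fo'$ once $d$ is larger than a fixed bound.

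Let $\fp$ lie under a maximal ideal of $\fo'$, and let $R$ be a complete discrete valuation ring with algebraically closed residue field that dominates the localization there. Take $\nu=N=\ell$ in \S\ref{sec:linking}, and put
\[
\alpha=\zeta\,\chi^{\nu_0+2m\ell}\,(\gamma^\flat)^{\ell-1}a^\flat,\qquad
\psi=\zeta'\,(\chi')^{\nu_0+2m\ell}\,(\gamma_1^\flat\cdots\gamma_\rho^\flat)^{\ell-1}b^\flat.
\]
Here $\zeta$ and $\zeta'$ are sections, nonzero at the tautological points, which bring the twists up to $L_d^{\boxtimes D}$ and $L_d^{\boxtimes D'}$. The other factors use a multiple of $A$ that is linear in $\ell$. So $\zeta$ and $\zeta'$ exist for $d\geq C\ell$, with $C$ independent of $\fp$.

The sections $(\gamma^\flat)^\ell$ and $(\gamma_j^\flat)^\ell$ are divisible by $\ell$, because $u_i^\ell=t_i^\ell=0$. At each non-tautological tuple, $\chi$ and $\chi'$ take values in $(u,t)$, and $(u,t)^{2m\ell}=0$ in $T$. Thus $\alpha$ and $\psi$ are $\ell$-cycles, and
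\[
\lk(\alpha,\psi)=(\text{unit})\cdot\frac{\gamma^\ell}{\ell}\,(\gamma_1\cdots\gamma_\rho)^{\ell-1}.
\]
Put $v_i=u_it_i$ and $\vartheta_j=\sum_i\kappa_ia_j(y_i)v_i$. The congruences in Theorem~\ref{thm:families}(3) were obtained in characteristic $0$, so they hold over $R$ modulo $(t)^2+(t)(u)^2$. Grade $T$ by the degrees in $u$ and in $t$. The component of $\gamma^\ell(\gamma_1\cdots\gamma_\rho)^{\ell-1}/\ell$ in which both degrees equal $\ell+\rho(\ell-1)$ is
\[
\kappa_0^\ell\,\frac{\vartheta_1^\ell}{\ell}\,(\vartheta_1\cdots\vartheta_\rho)^{\ell-1}.
\]
By Lemma~\ref{lem:frobenius}, it is nonzero modulo $\pi$. Proposition~\ref{prop:linking} therefore gives torsion in $K_{p,q}(X,B;L_d)\otimes R$, and hence $\fp$-torsion in $K_{p,q}(X,B;L_d)$. The range of $p$ is determined by the Hilbert polynomials of $Y$ and $Z$ and the sizes of $D$ and $D'$, none of which depends on $\fp$.
\end{proof}

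\begin{proof}[Proof of Theorem~\ref{thm:ver} (1)]
Apply Theorem~\ref{thm:linear} to $\PP^n_\ZZ$ with $q=2$. The range of $p$ is nonempty once $d$ exceeds a fixed bound, so the claim follows from \eqref{eq:uct} after enlarging $C$.
\end{proof}

\section{Further Questions}\label{sec:questions}

We have not computed any of our constants, and the degrees required by our construction are probably far larger than necessary.

\begin{question}
What is the least $d$ for which the $d$-uple embedding of $\PP^2$ has torsion?
\end{question}

Theorem~\ref{thm:ver} shows that all primes up to a constant multiple of $d$ occur. It gives no upper bound on the primes that occur.

\begin{question}
How fast does the largest torsion prime of the $d$-uple embedding of $\PP^n$ grow with $d$? Is it bounded by a polynomial?
\end{question}

Near the middle of a row, Theorem~\ref{thm:main} gives a jump of size at least $2^{r_d-O(d^{n-1})}$, while the Betti numbers themselves are at most $2^{r_d+O(\log d)}$. This leaves the relative size of the jump open.

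\begin{question}
Fix $\ell$. For $p$ near $r_d/2$, how does the jump in $\dim K_{p,q}$ compare with its value in characteristic $0$ as $d\to\infty$?
\end{question}

\begin{thebibliography}{99}

\bibitem{And} J.~L. Andersen, \emph{Determinantal rings associated with symmetric matrices: a counterexample}, Ph.D. thesis, University of Minnesota, 1992.

\bibitem{BEY} C.~Booms-Peot, D.~Erman, and J.~Yang, \emph{Characteristic dependence of syzygies of random monomial ideals}, SIAM J. Discrete Math. \textbf{36} (2022), 682--701; arXiv:2007.13914.

\bibitem{BEGY} J.~Bruce, D.~Erman, S.~Goldstein, and J.~Yang, \emph{Conjectures and computations about Veronese syzygies}, Exp. Math. \textbf{29} (2020), 398--413.

\bibitem{CCDL} W.~Castryck, F.~Cools, J.~Demeyer, and A.~Lemmens, \emph{Computing graded Betti tables of toric surfaces}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6869--6903.

\bibitem{Con} B.~Conrad, \emph{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.

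\bibitem{EEL} L.~Ein, D.~Erman, and R.~Lazarsfeld, \emph{A quick proof of nonvanishing for asymptotic syzygies}, Algebr. Geom. \textbf{3} (2016), 211--222.

\bibitem{EL} L.~Ein and R.~Lazarsfeld, \emph{Asymptotic syzygies of algebraic varieties}, Invent. Math. \textbf{190} (2012), 603--646.

\bibitem{ELY} L.~Ein, R.~Lazarsfeld, and D.~Yang, \emph{A vanishing theorem for weight-one syzygies}, Algebra Number Theory \textbf{10} (2016), 1965--1981.

\bibitem{EGH} D.~Eisenbud, M.~Green, and J.~Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. \textbf{33} (1996), 295--324.

\bibitem{GL} M.~Green and R.~Lazarsfeld, \emph{The nonvanishing of certain Koszul cohomology groups}, appendix to M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem{Har} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, Springer, 1966.

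\bibitem{Has} M.~Hashimoto, \emph{Determinantal ideals without minimal free resolutions}, Nagoya Math. J. \textbf{118} (1990), 203--216.

\bibitem{Jon} J.~Jonsson, \emph{More torsion in the homology of the matching complex}, Experiment. Math. \textbf{19} (2010), 363--383.

\bibitem{KMRR} A.~Kyomuhangi, E.~Marangone, C.~Raicu, and E.~Reed, \emph{Cohomology on the incidence correspondence and related questions}, arXiv:2411.13450.

\bibitem{Park} J.~Park, \emph{Asymptotic vanishing of syzygies of algebraic varieties}, Comm. Amer. Math. Soc. \textbf{2} (2022), 133--148.

\bibitem{Singh} A.~K. Singh, \emph{$p$-torsion elements in local cohomology modules}, Math. Res. Lett. \textbf{7} (2000), 165--176.

\bibitem{Voi} C.~Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a $K3$ surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\end{thebibliography}

\end{document}
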